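\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\tH}{\widetilde H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\epi}{epi}
\DeclareMathOperator{\mass}{mass}

\title[Monge--Amp\`ere functions: approximation and regularity]{Monge--Amp\`ere functions: failure of smooth approximation and sharp regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove, in every dimension $n\ge4$, Fu's conjecture that every Monge--Amp\`ere function is a limit of smooth functions whose gradient graphs have locally bounded volume. The example also gives a Lipschitz domain in $\R^5$ that has a normal cycle but cannot be approximated by smooth domains of bounded total curvature. We prove that the functions which are approximable belong to $C^{0,2/(n+1)}_{\rm loc}\cap W^{1,2n/(n-1)}_{\rm loc}$, and that both exponents are sharp. For $n\ge3$ even their continuity was unknown. Finally, every Monge--Amp\`ere function of three variables, approximable or not, is continuous and twice differentiable almost everywhere.
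\end{abstract}
\maketitle

\section{Introduction}

Let $U\subset\R^n$ be open, and let $(x,p)$ be coordinates on $U\times\R^n$. A function $f\in W^{1,1}_{\rm loc}(U)$ is \emph{Monge--Amp\`ere} if there is a locally integral $n$-current $T$ in $U\times\R^n$ such that:
\begin{itemize}
\item $\partial T=0$ and $T\llcorner\omega=0$, where $\omega=\sum dx_i\wedge dp_i$;
\item $T$ has finite mass over each compact subset of $U$;
\item $T(\psi\,dx_1\wedge\dots\wedge dx_n)=\int\psi(x,\nabla f(x))\,dx$ for all $\psi\in C_c(U\times\R^n)$.
\end{itemize}
By theorems of Fu \cite{Fu89} and Jerrard \cite{Je}, such a current is unique. It is denoted $\D(f)$, and uniqueness implies that it depends locally on $f$. It is the analogue for functions of the normal cycle of a singular set.

For $\varphi\in C^2$, the current $\D(\varphi)$ is the graph of $\nabla\varphi$. Its mass over $K$ is comparable to
\[
\M(\varphi;K)=\sum_{|I|=|J|}\int_K\bigl|\det(\partial_i\partial_j\varphi)_{i\in I,j\in J}\bigr|,
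\]
where the empty minor is $1$. A \emph{strong approximation} of $f$ is a sequence $\varphi_k\in C^2(U)$ with $\varphi_k\to f$ in $L^1_{\rm loc}$ and $\sup_k\M(\varphi_k;K)<\infty$ for every compact $K\subset U$. Strongly approximable functions are Monge--Amp\`ere.

\subsection*{Previous results}
Fu \cite{Fu11} proved that a strong approximation is locally uniformly bounded and converges a.e., and that its upper and lower limits are twice differentiable a.e. He proposed that every Monge--Amp\`ere function is strongly approximable, a statement that Fu and Scott \cite{FS} call a fundamental conjecture. He also conjectured that his differentiability theorem holds for all Monge--Amp\`ere functions, and noted that for $n>2$ it was unknown whether they are continuous or even locally bounded.

The approximation conjecture is supported by several results. Differences of convex functions are strongly approximable, by Pokorn\'y and Rataj \cite{PR}. In the plane, smooth and piecewise linear approximation with bounded mass are equivalent, by Brehm and K\"uhnel \cite{BK} and Fu and Scott \cite{FS}. For sets, Cohen-Steiner and Commaret \cite{CC} recently proved that compact definable sets and WDC sets are limits of smooth domains whose normal cycles have bounded mass.

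\subsection*{New results}

\begin{mainthm}\label{A}
For every $n\ge4$ there is a Lipschitz Monge--Amp\`ere function $f$ on $\R^n$ that is not strongly approximable in any neighbourhood of $0$. Moreover, $f$ is a uniform limit of piecewise linear functions $f_J$ with $\D(f_J)\to\D(f)$ in mass over compact sets.
\end{mainthm}

The proof needs uniform convergence of strong approximations. This follows from a new a priori estimate. Write $Q_r=[-r,r]^n$, and for $\emptyset\ne I\subset\{1,\dots,n\}$ let $D_I^2f=(\partial_i\partial_jf)_{i,j\in I}$.

\begin{mainthm}\label{B}
Let $n\ge2$, $\alpha=\frac2{n+1}$ and $p_*=\frac{2n}{n-1}$. Every $f\in C^2(Q_4)$ satisfies
\begin{equation}\label{main}
\|f\|_{C^{0,\alpha}(Q_1)}+\|\nabla f\|_{L^{p_*}(Q_1)}\le C_n\Bigl(\|f\|_{L^1(Q_4)}+\sum_{I\neq\emptyset}\Bigl(\int_{Q_4}|\det D_I^2f|\Bigr)^{1/|I|}\Bigr).
\end{equation}
Hence every strong approximation converges locally uniformly, and its limit lies in $C^{0,\alpha}_{\rm loc}\cap W^{1,p_*}_{\rm loc}$.

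This is sharp. For every modulus $\varpi(h)=o(h^\alpha)$ there is a compactly supported strongly approximable function whose modulus of continuity is not $O(\varpi)$ and whose gradient lies in no $L^p$ with $p>p_*$.
\end{mainthm}

For compact sets, write $X_k\to X$ if every neighbourhood of $X$ contains $X_k$ for large $k$, and every compact subset of the interior of $X$ lies in $X_k$ for large $k$. Any decreasing sequence with intersection $X$ converges in this sense.

\begin{mainthm}\label{C}
There is a compact Lipschitz domain $X\subset\R^5$, homeomorphic to a ball, which admits a normal cycle and has the following property. For all compact smooth domains $X_k\to X$, the total absolute Gauss--Kronecker curvature of $\partial X_k$ tends to infinity.
\end{mainthm}

Our last result settles Fu's regularity questions in the first open dimension.

\begin{mainthm}\label{D}
If $n\le3$, every Monge--Amp\`ere function has a continuous representative $f$. For a.e.\ $x_0$ there is a quadratic polynomial $P$ with $f(x)-P(x)=o(|x-x_0|^2)$.
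\end{mainthm}

We do not settle the approximation conjecture for $n=2,3$. Nor do we know whether Theorem \ref{D} holds for non-approximable functions when $n\ge4$.

\subsection*{Ideas}
The multiplicities of $\D(f)$ record Euler characteristics, whereas a smooth approximation must obey the Morse inequalities, which involve Betti numbers. We build a periodic function for which the former cancel at every vertex and the latter do not. The cancellation comes from the fact, familiar from \cite{NS}, that ``not all equal'' is a polynomial of degree two in three Boolean variables.

The exponent in Theorem \ref{B} was suggested by Viterbo's inequality between the volume and the displacement energy of a Lagrangian submanifold \cite{Vi}. The key step, Lemma \ref{tilt}, is a quantitative relative of the inversion theorems for the persistent homology transform \cite{CMT,GLM}. None of these results is used in the proofs.

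Homology is singular homology with $\Z/2$ coefficients. Reduced homology $\tH$ includes degree $-1$.

\section{Proof of Theorem \ref{B}}

\subsection{Two topological lemmas}
Call a continuous function $S$ \emph{$(t,\eta)$-essential} if the map $\tH_*(\{S<t\})\to\tH_*(\{S<t+\eta\})$ is nonzero. The first lemma says that persistent homology in a slice survives in the whole space after a suitable tilt.

\begin{lemma}\label{tilt}
Let $W$ be a compact box, let $S$ be continuous on $W\times[-\rho,\rho]$, and let $\eta,R>0$ satisfy $|S(w,y)-S(w,0)|\le\eta+R|y|$. If $S(\cdot,0)$ is $(t,5\eta)$-essential, then $S-qy$ is $(t',\eta)$-essential for some $|q|\le R$ and some $t'\in[t,t+5\eta]$.
\end{lemma}

\begin{proof}
Suppose not. Choose $-R=q_0<\dots<q_k=R$ with $(q_{j+1}-q_j)\rho\le\eta$, and put
\begin{gather*}
A^j_s=\{S-q_jy<s\},\qquad B^j_s=A^j_s\cap A^{j+1}_s,\\
U_s=\bigcup_jA^j_s=A^0_s\cup A^k_s,\qquad V_s=A^0_s\cap A^k_s=\{S+R|y|<s\}.
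\end{gather*}
For $s\in[t,t+5\eta]$, the inclusion $A^j_s\subset A^j_{s+\eta}$ is zero on $\tH_*$. So is $B^j_s\subset B^j_{s+2\eta}$, because
\[
B^j_s\subset A^j_s\subset A^j_{s+\eta}\subset B^j_{s+2\eta}.
\]

Since $S-qy$ is affine in $q$, the indices $j$ for which a given singular simplex lies in $A^j_s$ form an interval. Hence the sequence of augmented chain complexes
\[
0\to\bigoplus_{j<k}\widetilde C(B^j_s)\to\bigoplus_{j\le k}\widetilde C(A^j_s)\to\sum_j\widetilde C(A^j_s)\to0
\]
is exact. The last complex computes $\tH_*(U_s)$, as the $A^j_s$ are open. We obtain an exact sequence, natural in $s$,
\[
\bigoplus_j\tH_{d+1}(A^j_s)\to\tH_{d+1}(U_s)\to\bigoplus_j\tH_d(B^j_s).
\]
A class in $\tH_{d+1}(U_{t+\eta})$ therefore comes from the left-hand group at level $t+3\eta$, and vanishes at level $t+4\eta$.

Now let $c\in\tH_d(V_t)$. It vanishes in $A^0_{t+\eta}$ and in $A^k_{t+\eta}$. By the Mayer--Vietoris sequence of these two sets, its image in $\tH_d(V_{t+\eta})$ is the boundary of a class in $\tH_{d+1}(U_{t+\eta})$. Thus $c$ vanishes in $V_{t+4\eta}$. But the inclusion of sublevel sets of $S(\cdot,0)$ factors as
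\[
\{S(\cdot,0)<t\}\to V_t\subset V_{t+4\eta}\to\{S(\cdot,0)<t+5\eta\},
\]
through the maps $w\mapsto(w,0)$ and $(w,y)\mapsto w$. This contradicts the hypothesis.
\end{proof}

\begin{lemma}\label{deform}
Let $S$ be $C^1$ on a compact box, and let $s<s'$. Suppose that $\{S<s\}\subset\{S<s'\}$ is not a homotopy equivalence. Then the restriction of $S$ to some relatively open face, possibly a vertex or the interior, has a critical point with value in $[s,s']$.
\end{lemma}

\begin{proof}
Otherwise, at each point of $S^{-1}[s,s']$ choose a vector $V$ parallel to its face with $dS(V)<-1$. As a constant field, it is tangent to all faces near that point. A partition of unity gives a smooth field tangent to all faces, with $dS(V)\le0$ everywhere and $dS(V)\le-1$ on $S^{-1}[s,s']$. Its flow provides a homotopy inverse.
\end{proof}

\subsection{The cost of a steep increment}

\begin{proposition}\label{jump}
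Let $f\in C^2(Q_1)$ satisfy $|f|\le1$ and $\int_{Q_1}|\det D^2_If|\le1$ for all $I$. Suppose that $0<h<1$, that $a=f(he_1)-f(0)>0$, and that
\begin{equation}\label{apriori}
|f(x)-f(x')|\le Ka\,(|x-x'|/h)^\alpha\qquad(x,x'\in Q_1).
\end{equation}
Then $a\le C(n,K)h^\alpha$.
\end{proposition}

\begin{proof}
Put $m=n-1$, $\Lambda=a/h$ and $\eta=a/(4\cdot5^m)$. Note that $a\le2$. We may assume $\Lambda>100$, since otherwise $a\le100h^\alpha$. As $\alpha<1$, \eqref{apriori} gives
\begin{equation}\label{coarse}
|f(x)-f(x')|\le\eta+R|x-x'|,\qquad R=C_1\Lambda,
\end{equation}
with $C_1=C_1(n,K)\ge1$. Set
\[
\rho=\frac{\sqrt a}{100\,mC_1},\qquad \sigma=\frac{\eta}{4m\rho}.
\]
Both are constant multiples of $\sqrt a$.

\emph{Step 1: choice of a box.} Write $x=(x_1,y)$ and consider
\[
B=[-1,1]\times\prod_{i=2}^n[-\rho_i,\rho_i],\qquad \rho_i\in(\rho,2\rho).
\]
For $J\subset\{2,\dots,n\}$, a \emph{$J$-face} is a closed face of $B$ whose free coordinates are those in $\{1\}\cup J$. There are $3^m$ such faces in all. By Fubini's theorem, we can choose the $\rho_i$ so that every $J$-face $\Phi$ satisfies
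\[
\int_\Phi|\det D^2_{\{1\}\cup J}f|\le3^m\rho^{|J|-m}.
\]
Let $Z_\Phi\subset\R\times\R^J$ be the image of $\Phi$ under $(\partial_if)_{i\in\{1\}\cup J}$. The area formula gives
\begin{equation}\label{Z}
|Z_\Phi|\le3^m\rho^{|J|-m}.
\end{equation}

\emph{Step 2: an essential tilt.} Fix $\lambda\in[\Lambda/4,\Lambda/2]$. Put $g=f-\lambda x_1$ and $t=f(0)+a/4$. Then $g(0)<t$ and $g(e_1)<t$, while $g(he_1)\ge t+a/4$. So the restriction of $g$ to the segment $[-1,1]\times\{0\}$ is $(t,5^m\eta)$-essential, in degree zero.

Apply Lemma \ref{tilt} $m$ times, adding one variable at a time. Its hypothesis holds at each step by \eqref{coarse}. Writing $S_q=g-q\cdot y$, we find $q^0\in[-R,R]^m$ and $t'\in[t,t+a/2]$ such that $S_{q^0}$ is $(t',\eta)$-essential on $B$.

\emph{Step 3: critical points.} Let $|q-q^0|_\infty\le\sigma$ and $s=t'+\eta/2$, so that $|s|\le4$. We have $|S_q-S_{q^0}|\le\eta/2$ on $B$, hence
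\[
\{S_{q^0}<t'\}\subset\{S_q<s\}\subset\{S_{q^0}<t'+\eta\}.
\]
It follows that $\tH_*(\{S_q<s\})\ne0$. On the other hand, since $|f|\le 1$,
\[
\{S_q<s\}\subset\{x\in B:-\lambda x_1-q\cdot y<s+1\}\subset\{S_q<s+2\},
\]
and the middle set is convex and contains $e_1$. By Lemma \ref{deform}, $S_q$ has a critical point on some face, with value in $[s,s+2]$. At that point
\[
\lambda|x_1|\le|S_q|+|f|+|q\cdot y|\le 7+2mR\rho+\eta/2\le8+0.03\Lambda<\lambda .
\]
Thus $|x_1|<1$. The point therefore lies in the relative interior of a $J$-face $\Phi$, and $(\lambda,q_J)\in Z_\Phi$.

\emph{Step 4: integration.} Step 3 applies to every $q$ in a cube of side $2\sigma$. With $Z_\Phi^\lambda=\{q_J:(\lambda,q_J)\in Z_\Phi\}$, we get
\[
(2\sigma)^m\le\sum_\Phi(2\sigma)^{m-|J|}\,|Z_\Phi^\lambda|,
\]
where counting measure is used if $J=\emptyset$. Integrating in $\lambda$ and using \eqref{Z},
\[
\Lambda/4\le3^m\sum_\Phi(2\sigma)^{-|J|}\rho^{|J|-m}\le Ca^{-m/2}.
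\]
That is, $a^{(n+1)/2}\le Ch$.
\end{proof}

\subsection{Proof of the estimate}
Both sides of \eqref{main} are homogeneous of degree one. Let $E$ be the bracket on the right.

\emph{The supremum.} We recall Fu's argument \cite{Fu11}. Normalize $E=1$. By averaging, choose $r_i\in(3,4)$ so that $|f|\le C$ at the vertices of $\prod[-r_i,r_i]$, and $\int_\Phi|\det D^2(f|_\Phi)|\le C$ for each face $\Phi$ of positive dimension. Alexandrov's maximum principle \cite[Lemma 9.2]{GT} gives
\[
\sup_\Phi|f|\le\sup_{\partial\Phi}|f|+C\Bigl(\int_\Phi|\det D^2(f|_\Phi)|\Bigr)^{1/\dim\Phi}.
\]
Induction on $\dim\Phi$ yields $\sup_{Q_3}|f|\le CE$. We may therefore renormalize so that $|f|\le1$ on $Q_3$ and $\int_{Q_3}|\det D_I^2f|\le1$ for all $I$. It remains to bound the left side of \eqref{main} by $C_n$.

\emph{The H\"older seminorm.} Let $\delta(x)=3-|x|_\infty$ and
\[
H=\sup\ \min(\delta(x),\delta(x'))^{n+1}\,\frac{|f(x)-f(x')|}{|x-x'|^\alpha},
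\]
the supremum being over $x,x'\in Q_3$ that differ in exactly one coordinate. This is finite, and we may assume it is positive. Choose a pair giving at least $H/2$, with $\delta(x)\le\delta(x')$, and put $r=\delta(x)/3\le1$. If $|x-x'|\ge r$, then $H\le C$ because $|f|\le1$.

Otherwise let $h=|x-x'|/r$ and $\tilde f(\xi)=\pm r^nf(x+rO\xi)$ on $Q_1$. Here the signed permutation matrix $O$ and the sign are chosen so that $x'=x+rhOe_1$ and $\tilde f(he_1)>\tilde f(0)$. The rescaling multiplies the integral of a $k\times k$ minor by $r^{nk+2k-n}\le1$. On $x+rQ_1$ we have $\delta\ge\frac23\delta(x)$, so the choice of the pair gives \eqref{apriori} for $\tilde f$, with $K=2n(3/2)^{n+1}$. Proposition \ref{jump} now yields
\[
r^{n+\alpha}|f(x)-f(x')|\le C|x-x'|^\alpha .
\]
Hence $H\le C$ in both cases, and $[f]_{C^{0,\alpha}(Q_1)}\le H_0$ for a constant $H_0=H_0(n)$.

\emph{The gradient.} We use an interpolation argument of the type in \cite{Ni}. Let $v$ be the restriction of $f$ to an axis-parallel segment of length $2$ in $Q_1$. A component of $\{|v'|>\lambda\}$ of length $\ell$ satisfies $\lambda\ell\le H_0\ell^\alpha$. Since $1/(1-\alpha)=p_*-1$, this means $\ell\le(H_0/\lambda)^{p_*-1}$. For $\lambda>H_0$, each component therefore has an endpoint at which $|v'|=\lambda$. Thus
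\[
\lambda^{p_*-1}\,|\{|v'|>\lambda\}|\le2H_0^{p_*-1}\,\#\{|v'|=\lambda\}\qquad(\lambda>H_0).
\]
Integrating in $\lambda$ gives $\int|v'|^{p_*}\le C+C\int|v''|$. Integrating over the segments completes the proof of \eqref{main}. The assertions about strong approximations follow by rescaling, the Arzel\`a--Ascoli theorem and weak compactness.

\subsection{Sharpness}
Fix $\beta\in C_c^\infty((-1,1)^n)$ with $\beta(0)=1$. For $a_j\downarrow0$ rapidly, put
\[
h_j=2^ja_j^{(n+1)/2}\le\sqrt{a_j},\qquad \beta_j(x_1,y)=a_j\,\beta(x_1/h_j,\,y/\sqrt{a_j}).
\]
Every nonempty Hessian minor of $\beta_j$ has $L^1$ norm at most $Ca_j^{(n+1)/2}/h_j=C2^{-j}$. Translate the $\beta_j$ to have disjoint supports in a bounded set. Their sum is strongly approximated by its partial sums. If $a_j$ decreases fast enough, then
\[
\frac{a_j}{\varpi(h_j)}=\frac{(2^{-j}h_j)^\alpha}{\varpi(h_j)}\to\infty,\qquad
\int|\partial_1\beta_j|^p=c_p\,2^{j(1-p)}a_j^{\,n-p(n-1)/2}\to\infty
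\]
for every $p>p_*$. This proves Theorem \ref{B}. \qed

\section{Proof of Theorem \ref{A}}

\subsection{Additivity}
A \emph{lattice function} is one obtained from finitely many affine functions by taking maxima and minima. We use the fact that convex functions are Monge--Amp\`ere, with $\D$ supported on the graph of the subdifferential \cite{Fu89}.

\begin{lemma}\label{add}
Lattice functions are Monge--Amp\`ere. If $g,g_1,\dots,g_m$ are lattice functions and $1_{\epi g}=\sum c_i1_{\epi g_i}$ over an open set $U$, with $c_i\in\Z$, then $\D(g)=\sum c_i\D(g_i)$ over $U$.
\end{lemma}

\begin{proof}
Suppose first that the $g_i$ are known to be Monge--Amp\`ere. The hypothesis says that $\delta_{g(x)}=\sum c_i\delta_{g_i(x)}$. At a.e.\ $x$, distinct affine functions among the finitely many involved take distinct values. At such $x$ it follows that $\delta_{\nabla g(x)}=\sum c_i\delta_{\nabla g_i(x)}$. So $\sum c_i\D(g_i)$ satisfies all the axioms for $\D(g)$.

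For any lattice function $g$, inclusion--exclusion writes $1_{\epi g}$ as an integer combination of indicators of epigraphs of maxima of affine functions. These maxima are convex, so $g$ is Monge--Amp\`ere by the first paragraph.
\end{proof}

For a Monge--Amp\`ere function $g$, let $\nu_k(g;A)$ be the sum of the total variations over $A$ of those components $\D(g)\llcorner(dx_I\wedge dp_J)$ with $|I|=n-k$ and $|J|=k$. The mass of $\D(g)$ over $A$ is at most $\sum_k\nu_k(g;A)$. If a lattice function $g$ is independent of $x_i$, then $\D(g)$ is supported in $\{p_i=0\}$, so $\nu_n(g;\cdot)=0$.

\subsection{A periodic function with no mass in top degree}
Let $n=4$ and $u_i(x)=\operatorname{dist}(x_i,2\Z)\in[0,1]$. Define
\[
F=\operatorname{median}\bigl(\min(u_1,u_2,u_3),\ u_4,\ \max(u_1,u_2,u_3)\bigr).
\]
On bounded sets, $F$ and the $u_i$ agree with lattice functions. Let $b_i=1_{\epi u_i}$. A point lies in $\epi F$ exactly when $b_1=b_2=b_3=1$, or when $b_4=1$ and $b_1,b_2,b_3$ are not all equal. Hence
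\[
1_{\epi F}=b_1b_2b_3+b_4\,(b_1+b_2+b_3-b_1b_2-b_1b_3-b_2b_3).
\]
Writing $\vee$ for the maximum, Lemma \ref{add} gives
\[
\D(F)=\D(u_1\vee u_2\vee u_3)+\sum_{i\le3}\D(u_i\vee u_4)-\sum_{i<j\le3}\D(u_i\vee u_j\vee u_4).
\]
Each function on the right omits a variable. Therefore
\begin{equation}\label{zero}
\nu_4(F;\cdot)=0 .
\end{equation}

For an integer $N\ge2$, put $w(s)=\min(1,\max(N-|s|,0))$ and
\[
G_N=\min\bigl(F,w(x_1),\dots,w(x_4)\bigr),\qquad g_N(x)=N^{-1}G_N(Nx).
\]
Then $g_N$ is a nonnegative $1$-Lipschitz lattice function supported in $Q_1$. On $Q_{1/2}$ it equals $N^{-1}F(Nx)$.

\begin{lemma}\label{upper}
The mass of $\D(g_N)$ over $Q_1$ is at most $CN^3$.
\end{lemma}

\begin{proof}
Cover $Q_N$ by the cubes $z+(-1,1)^4$ with $z\in\Z^4\cap Q_N$. Up to translation, the restrictions of $G_N$ to these cubes belong to a finite list independent of $N$. So $\D(G_N)$ has mass at most $C$ over each cube. On all but $O(N^3)$ of them, $G_N=F$. By \eqref{zero},
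\[
\nu_4(G_N;Q_N)\le CN^3,\qquad \nu_k(G_N;Q_N)\le CN^4\quad(k\le3).
\]
The map $(x,p)\mapsto(x/N,p)$ carries $\D(G_N)$ to $\D(g_N)$ and multiplies $\nu_k$ by $N^{k-4}$.
\end{proof}

\subsection{Every smoothing has large mass}

\begin{lemma}\label{lower}
There is $c>0$ such that the following holds for all large $N$. If $\varphi\in C^2(Q_{1/2})$ and $|\varphi-g_N|<1/(8N)$ on $Q_{1/2}$, then $\M(\varphi;Q_{1/2})\ge cN^4$.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is smooth. Let $V=\{v\in\frac4N\Z^4:|v|\le\frac1{10}\}$, so that $\#V\ge cN^4$. For $v\in V$ define a $3$-cube, a $2$-sphere and a loop:
\begin{gather*}
C_v=v+\tfrac1N\bigl([0,2]^3\times\{0\}\bigr),\qquad \Sigma_v=\partial C_v,\\
\gamma_v=v+\tfrac1N\,\partial\bigl([1,3]\times\{1\}\times\{1\}\times[-1,1]\bigr).
\end{gather*}
On $N\Sigma_v$ we have $u_4=\min(u_1,u_2,u_3)=0$. On $N\gamma_v$ we have either $u_2=u_4=1$ or $u_1=u_2=u_3=1$. Hence
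\begin{equation}\label{values}
g_N=0\ \text{ on }\Sigma_v,\qquad g_N=1/N\ \text{ on }\gamma_v,\qquad 0\le g_N\le1/N .
\end{equation}
The loop $\gamma_v$ meets $C_v$ once, transversally, and misses $C_{v'}$ for $v'\ne v$. So the linking numbers are
\begin{equation}\label{link}
\operatorname{lk}(\Sigma_{v'},\gamma_v)=\delta_{vv'} .
\end{equation}

For $y\in\R^4$ with $|y|\le\frac1{10}$, put
\[
\Psi_y(x)=\varphi(x)+\tfrac1{100}|x-y|^2,\qquad Y_t=\{\Psi_y\le t\},\qquad \tau_v=\tfrac1{100}|v-y|^2 .
\]
The critical points of $\Psi_y$ are the preimages of $y$ under $x\mapsto x+50\nabla\varphi(x)$. By Sard's theorem, $\Psi_y$ is a Morse function for a.e.\ $y$. Fix such a $y$.

The set $C_v\cup\gamma_v$ lies within $4/N$ of $v$, so on it the quadratic term differs from $\tau_v$ by less than $1/(8N)$. Let $I_v=\tau_v+[\frac1{4N},\frac3{4N}]$. For $t\in I_v$, \eqref{values} gives
\[
\Sigma_v\subset Y_t,\qquad \gamma_v\cap Y_t=\emptyset,\qquad C_v\subset Y_{t+1/N}.
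\]
For such $t$ and large $N$, the set $Y_{t+1/N}$ lies in $\{|x|\le0.4\}$, away from $\partial Q_{1/2}$.

Let $k(t)=\#\{v:t\in I_v\}$. By \eqref{link}, the corresponding $k(t)$ spheres are independent in $H_2(Y_t)$. They all bound in $Y_{t+1/N}$. Hence $\dim H_3(Y_{t+1/N},Y_t)\ge k(t)$. By Morse theory, for a.e.\ $t$ the function $\Psi_y$ has at least $k(t)$ critical points with values in $(t,t+1/N)$.

Now integrate in $t$. Each critical point is counted on an interval of length $1/N$, and $\int k(t)\,dt=\#V/(2N)$. So $\Psi_y$ has at least $\#V/2$ critical points. Integrating in $y$ and using the area formula,
\[
cN^4\le\int_{Q_{1/2}}|\det(\mathrm{Id}+50D^2\varphi)|\le C\,\M(\varphi;Q_{1/2}).\qedhere
\]
\end{proof}

\subsection{The counterexample}
For $j\ge1$ let $N_j=256^j$ and $\sigma_j=128^{-j}$. Then
\[
\sigma_j^4N_j^3=16^{-j},\qquad \sigma_j^4N_j^4=16^{j}.
\]
Put $c_j=2\sigma_je_1$. The cubes $K_j=c_j+\sigma_jQ_1$ are disjoint and shrink to $0$. Define
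\[
h_j(x)=\sigma_j^2\,g_{N_j}\Bigl(\frac{x-c_j}{\sigma_j}\Bigr),\qquad f_J=\sum_{j\le J}h_j,\qquad f=\sum_{j\ge1}h_j .
\]
These functions are $1$-Lipschitz, and $f_J\to f$ uniformly.

The rescaling dilates both $x$ and $p$ by $\sigma_j$. So by Lemma \ref{upper}, the cycle $\D(h_j)-\D(0)$, which is supported over $K_j$, has mass at most $C16^{-j}$. Therefore the currents
\[
\D(f_J)=\D(0)+\sum_{j\le J}\bigl(\D(h_j)-\D(0)\bigr)
\]
converge in mass to a locally integral current. All the axioms pass to the limit, so $f$ is Monge--Amp\`ere. Since $\D(f)$ is supported in $\{|p|\le1\}$, $f$ also belongs to the narrower original class of \cite{Fu89}.

Suppose that $\varphi_k$ is a strong approximation of $f$ in a neighbourhood of a closed ball $K$ centred at $0$. By Theorem \ref{B}, $\varphi_k\to f$ uniformly on $K$. Fix a large $j$, so that $K_j\subset K$. For all large $k$, Lemma \ref{lower} applies to $\sigma_j^{-2}\varphi_k(c_j+\sigma_jx)$ and gives
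\[
\M(\varphi_k;K)\ge c\,\sigma_j^4N_j^4=c\,16^j .
\]
As $j$ is arbitrary, $\M(\varphi_k;K)\to\infty$, a contradiction.

For $n>4$, regard $f$ and the $f_J$ as independent of the additional variables. Their currents are products with the zero section, so $f$ is still Monge--Amp\`ere. A strong approximation near $0$ would converge locally uniformly. By Fubini's theorem, we could restrict its terms to suitable translates of $\R^4$, keeping $\M$ bounded. This would be a strong approximation in dimension four. \qed

\section{Proof of Theorem \ref{C}}

We use Fu's definition \cite{Fu94}; see also \cite{CC}. The normal cycle $N(X)$ of a compact $X\subset\R^d$ is the unique compactly supported Legendrian integral $(d-1)$-cycle in $\R^d\times S^{d-1}$ with the following property, if one exists. For a.e.\ half-space $H=\{\xi:\xi\cdot\nu\le t\}$, the slice at the direction $-\nu$, suitably oriented, has total multiplicity $\chi(X\cap H)$ over $H$. Polyhedra have normal cycles, and these are local and additive.

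With $f$ and $f_J$ as above, on $\R^4$, let
\[
X=\{(x,z):x\in Q_1,\ f(x)\le z\le1\},
\]
and define the polyhedra $P_J$ in the same way from $f_J$.

\emph{$X$ has a normal cycle.} For a lattice function $g$, the normal cycle of $\epi g$ is, up to a fixed sign, the image of $\D(g)$ under
\[
(x,p)\mapsto\Bigl((x,g(x)),\ \frac{(p,-1)}{\sqrt{1+|p|^2}}\Bigr).
\]
For convex $g$ this is the usual parametrization of the normal bundle. For general $g$, additivity and Lemma \ref{add} show that forgetting $z$ and converting the normal to a slope carries $N(\epi g)$ to $\pm\D(g)$. The claim follows because $N(\epi g)$ lies over the graph of $g$.

Consequently $\mass(N(P_J)-N(P_{J-1}))\le C16^{-J}$. So $N(P_J)$ converges in mass to a Legendrian integral cycle $T$, and the slices converge in mass for a.e.\ direction. Let $H$ be a half-space with $0\notin\partial H$. For large $J$, a homeomorphism supported in a small ball about $0$, disjoint from $\partial H$, carries $P_J$ to $X$. Then $\chi(P_J\cap H)=\chi(X\cap H)$. Hence $T=N(X)$.

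\emph{$X$ cannot be smoothed.} Let $X_k\to X$ be smooth domains, and fix a large $j$. Put $a=\sigma_j^2/N_j$. Transport $V,C_v,\Sigma_v,\gamma_v$ from Lemma \ref{lower} to $K_j$, keeping their names. By \eqref{values}, for large $k$ the domain $X_k$ contains
\[
\bigl(\Sigma_v\times[\tfrac a8,\tfrac{9a}8]\bigr)\cup\bigl(C_v\times\{\tfrac{9a}8\}\bigr)
\]
for each $v$, and all its points over $\gamma_v$ have $z>7a/8$.

For $|p|\le\sigma_j/32$, put $Y_t=X_k\cap\{z-p\cdot x\le t\}$. On $C_v\cup\gamma_v$ we have $|p\cdot(x-v)|\le a/8$. So for $t\in-p\cdot v+[a/4,3a/4]$:
\begin{itemize}
\item the sphere $\Sigma_v\times\{a/8\}$ lies in $Y_t$ and bounds in $Y_{t+a}$;
\item the projection of $Y_t$ to $\R^4$ misses $\gamma_v$.
\end{itemize}
By \eqref{link}, the spheres associated with a given $t$ are independent in $H_2(Y_t)$.

For a.e.\ $p$, the function $z-p\cdot x$ is Morse on $\partial X_k$, and each critical point attaches at most one cell to $Y_t$. Integrating in $t$ as in Lemma \ref{lower}, we find at least $\#V/2$ critical points. The unit vectors parallel to $(p,-1)$ fill a set of measure at least $c\sigma_j^4$. By the area formula for the Gauss map, the total absolute curvature of $\partial X_k$ is at least $c\sigma_j^4N_j^4=c16^j$ for all large $k$. \qed

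\section{Proof of Theorem \ref{D}}

Adding dummy variables, we may assume $n=3$. Let $T=\D(f)$ and $dx=dx_1\wedge dx_2\wedge dx_3$. Let $H_{ij}$ be the signed measure on $U\times\R^3$ obtained by contracting $T$ with the form $dx$ in which $dx_j$ is replaced by $dp_i$. Let $\mu$ be the sum of the total variation measures of all components of $T$ other than $T\llcorner dx$. It is finite over compact subsets of $U$.

\subsection{A uniform estimate on lines}
Let $\phi\in C^\infty(\R)$ have bounded $\phi'$ and $\phi''$, and let $\zeta\in C_c^\infty(U)$. We claim that
\begin{align}
\int\phi(\partial_if)\,\partial_j\zeta\,dx&=-\int\zeta\,\phi'(p_i)\,dH_{ij},\label{s1}\\
\int\phi(\partial_1f)\,\partial_2\partial_3\zeta\,dx&=-\int\partial_1\zeta\,\phi'(p_1)\,dH_{32}-T\bigl(\zeta\phi''(p_1)\,dp_1\wedge dp_3\wedge dx_3\bigr).\label{s2}
\end{align}

Equation \eqref{s1} is the identity $T(d\beta)=0$ for $\beta=\zeta\phi(p_i)\,\iota_{e_j}dx$. This form is not compactly supported in $p$, so first multiply it by a cutoff at $|p|\sim R$. Since $|\beta|\le C(1+|p|)$, the resulting error is at most a constant times the mass of $T$ in $\operatorname{spt}\zeta\times\{|p|\ge R\}$. This tends to zero. The other terms converge by dominated convergence, as $\nabla f\in L^1_{\rm loc}$.

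By \eqref{s1}, the left side of \eqref{s2} equals $-\int\partial_2\zeta\,\phi'(p_1)\,dH_{13}$. The relation $T\llcorner(\omega\wedge dx_2)=0$ says that $H_{13}=H_{31}$. Finally, $T(d\beta)=0$ for $\beta=\zeta\phi'(p_1)\,dp_3\wedge dx_3$, justified in the same way, reads
\[
\int\partial_2\zeta\,\phi'(p_1)\,dH_{31}=\int\partial_1\zeta\,\phi'(p_1)\,dH_{32}+T\bigl(\zeta\phi''(p_1)\,dp_1\wedge dp_3\wedge dx_3\bigr).
\]
This proves \eqref{s2}.

Fix $\psi\in C_c^\infty(U)$ with $\psi\ge0$ and support $K$. Given $\kappa\in C_c^\infty(\R^2)$, integrate twice to get $\theta(x_2,x_3)$ with $\partial_2\partial_3\theta=\kappa$ and $|\theta|\le\|\kappa\|_{L^1}$. Then
\[
\psi\kappa=\partial_2\partial_3(\psi\theta)-\partial_3(\theta\,\partial_2\psi)-\partial_2(\theta\,\partial_3\psi)+\theta\,\partial_2\partial_3\psi .
\]
Integrate this against $\phi(\partial_1f)$, using \eqref{s2} on the first term and \eqref{s1} on the next two. No derivative of $\theta$ remains, because $\partial_1\theta=0$. By $L^1$--$L^\infty$ duality,
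\begin{equation}\label{line}
\operatorname*{ess\,sup}_{x_2,x_3}\int\psi\,\phi(\partial_1f)\,dx_1\le C_\psi\Bigl(\int_K|\phi(\partial_1f)|\,dx+\int_{K\times\R^3}\bigl(|\phi'|+|\phi''|\bigr)(p_1)\,d\mu\Bigr).
\end{equation}
The same estimate holds in the other two coordinate directions.

\subsection{Continuity}
Take $\psi=1$ on a cube $Q\subset U$. Choose a smooth $\phi_\Lambda\ge0$ that vanishes on $[-\Lambda,\Lambda]$ and satisfies $|s|-\Lambda-1\le\phi_\Lambda(s)\le|s|$, with $\phi_\Lambda'$ and $\phi_\Lambda''$ bounded independently of $\Lambda$. By dominated convergence, the right side of \eqref{line} is at most some $\eps(\Lambda)$ that tends to $0$ as $\Lambda\to\infty$. So on almost every axis-parallel segment in $Q$,
\[
|f(x)-f(x')|\le(\Lambda+1)|x-x'|+\eps(\Lambda).
\]
The mollifications of $f$ inherit this bound on smaller cubes, and so are equicontinuous. Thus $f$ has a continuous representative, which we use from now on.

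\subsection{Second derivatives}
Write $T=T^a+T^s$, where $T^a$ is the part on which $dx$ does not vanish on the tangent plane. By the area formula, $T^s$ is concentrated over a Lebesgue null set. By the area formula and the last axiom, for a.e.\ $x$ the carrier of $T^a$ has exactly one point over $x$, namely $(x,\nabla f(x))$, with signed multiplicity one. Hence
\[
T^a(\beta)=\int\bigl\langle\beta(x,\nabla f(x)),\tau(x)\bigr\rangle\,dx,\qquad \tau(x)=\bigwedge_{j=1}^3\bigl(e_j,A(x)e_j\bigr),
\]
for a matrix field $A$, and $\tau\in L^1_{\rm loc}$. By \eqref{s1} with $\phi(s)=s$, we have $\nabla f\in BV_{\rm loc}$, and $A$ is the density of the absolutely continuous part of $D^2f$. In particular $A$ is symmetric.

Almost every $x_0$ has the following three properties:
\begin{itemize}
\item it is a Lebesgue point of $\tau$;
\item the mass of $T^s$ over $B(x_0,r)$ is $o(r^3)$;
\item $\nabla f$ is differentiable at $x_0$ in the $L^1$ sense, with derivative $A(x_0)$ \cite[\S6.1]{EG}.
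\end{itemize}
Fix such a point. Let $P$ be the quadratic polynomial with value $f(x_0)$, gradient $\nabla f(x_0)$ and Hessian $A(x_0)$ at $x_0$. Put
\[
f_r(x)=r^{-2}(f-P)(x_0+rx).
\]
Then $f_r(0)=0$, and $\nabla f_r\to0$ in $L^1(Q_2)$ as $r\to0$.

The current $\D(f-P)$ is the image of $T$ under the shear $(x,p)\mapsto(x,p-\nabla P(x))$, which sends $\tau(x_0)$ to $e_1\wedge e_2\wedge e_3$. The current $\D(f_r)$ is obtained from it by a translation and a dilation by $1/r$. So the measure $\mu_r$ associated with $f_r$ satisfies
\[
\mu_r(Q_2\times\R^3)\le Cr^{-3}\Bigl(\int_{x_0+rQ_2}|\tau-\tau(x_0)|+\|T^s\|\bigl((x_0+rQ_2)\times\R^3\bigr)\Bigr)\to0 .
\]

Apply \eqref{line} to $f_r$ in all three directions, with $\phi(s)=\sqrt{s^2+\eps^2}$ and with $\psi=1$ on $Q_1$ and supported in $Q_2$. Since $f_r$ is continuous, we obtain
\[
\limsup_{r\to0}\ \operatorname*{osc}_{Q_1}f_r\le C\eps\qquad\text{for every }\eps>0 .
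\]
Thus $f_r\to0$ uniformly on $Q_1$, which says that $f(x)-P(x)=o(|x-x_0|^2)$. \qed

\begin{thebibliography}{99}
\bibitem{BK} U. Brehm and W. K\"uhnel, \emph{Smooth approximation of polyhedral surfaces regarding curvatures}, Geom. Dedicata 12 (1982).
\bibitem{CC} D. Cohen-Steiner and A. Commaret, \emph{Continuity of the normal cycle with respect to $C^0$ topologies}, arXiv:2609.05732.
\bibitem{CMT} J. Curry, S. Mukherjee and K. Turner, \emph{How many directions determine a shape and other sufficiency results for two topological transforms}, arXiv:1805.09782.
\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{Fu89} J. H. G. Fu, \emph{Monge--Amp\`ere functions I}, Indiana Univ. Math. J. 38 (1989), 745--771.
\bibitem{Fu94} J. H. G. Fu, \emph{Curvature measures of subanalytic sets}, Amer. J. Math. 116 (1994), 819--880.
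\bibitem{Fu11} J. H. G. Fu, \emph{An extension of Alexandrov's theorem on second derivatives of convex functions}, Adv. Math. 228 (2011); arXiv:0908.0278.
\bibitem{FS} J. H. G. Fu and R. C. Scott, \emph{Piecewise linear approximation of smooth functions of two variables}, Adv. Math. 248 (2013); arXiv:1305.2220.
\bibitem{GLM} R. Ghrist, R. Levanger and H. Mai, \emph{Persistent homology and Euler integral transforms}, arXiv:1804.04740.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{Je} R. L. Jerrard, \emph{Some rigidity results related to Monge--Amp\`ere functions}, Canad. J. Math. 62 (2010), 320--354.
\bibitem{Ni} L. Nirenberg, \emph{An extended interpolation inequality}, Ann. Scuola Norm. Sup. Pisa 20 (1966).
\bibitem{NS} N. Nisan and M. Szegedy, \emph{On the degree of Boolean functions as real polynomials}, Comput. Complexity 4 (1994).
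\bibitem{PR} D. Pokorn\'y and J. Rataj, \emph{Normal cycles and curvature measures of sets with d.c.\ boundary}, Adv. Math. 248 (2013); arXiv:1209.2305.
\bibitem{Vi} C. Viterbo, \emph{Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. 13 (2000), 411--431.
\end{thebibliography}

\end{document}
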